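\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cd}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\si}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Lip}{Lip}


\begin{document}
\title{\bf The two weight $T1$ theorem for standard kernels:\\ iterated logarithms are the exact bumps}
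\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a singular integral operator on $\R^n$ whose kernel is only H\"older continuous, and let $\si,w$ be two measures. We prove that the two testing conditions on cubes characterize the boundedness of $T(\cdot\,\si):L^2(\si)\to L^2(w)$ whenever
\[
\sup_Q\ \si_Q\,w_Q\ \psi\Big(\max\Big\{\frac{P(Q,\si)}{\si_Q},\frac{P(Q,w)}{w_Q}\Big\}\Big)<\infty,
\qquad \psi=\log\log\cdots\log .
\]
Here $\si_Q$ is the average of $\si$, $P(Q,\si)$ is its Poisson average, and the number of logarithms is arbitrary. In particular, the Poisson $A_2$ condition and testing suffice for every Calder\'on-Zygmund operator, with no pivotal, energy or doubling hypothesis. The result is optimal when the H\"older exponent is less than $n$: if $\psi$ dominates no iterated logarithm, then even the weak type $(2,2)$ of $T$ and of its adjoint does not imply the strong type. We also obtain the $T1$ theorem for the maximal operator $T^*$ defined by smooth truncations.
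\end{abstract}

\section{Introduction and main results}

The two weight problem for a Calder\'on-Zygmund operator $T$ asks for which pairs of measures one has
\begin{equation}\label{problem}
\|T(f\si)\|_{L^2(w)}\le \fN\,\|f\|_{L^2(\si)}.
\end{equation}
The $A_2$ condition is not enough. One remedy is to ``bump'' it until it forces \eqref{problem} for all $T$ at once. Hyt\"onen and P\'erez \cite{HP} obtained quantitative estimates of this kind for $T$ and $T^*$, for the separated logarithmic bumps of \cite{CRV}. General separated Orlicz bumps in $L^2$ were treated recently by Zhou \cite{Z}. The strong type bump estimate in \cite{HP} is deduced from two weak type estimates by passing to sparse operators, for which testing conditions characterize the norm \cite{LSU1}. That passage discards the cancellation of $T$. To understand an individual operator one needs a testing theorem for $T$ itself.

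The testing constants $\fT$ and $\fT'$ are the best constants in
\begin{equation}\label{testing}
\int_Q|T(\chi_Q\si)|^2\,dw\le\fT^2\,\si(Q),\qquad
\int_Q|T'(\chi_Qw)|^2\,d\si\le(\fT')^2\,w(Q),
\end{equation}
where $Q$ is any cube and $T'$ is the transpose of $T$. Clearly $\fT,\fT'\le\fN$. Nazarov, Treil and Volberg \cite{NTV3,V} conjectured that, for the Hilbert transform, \eqref{testing} and the Poisson $A_2$ condition imply \eqref{problem}. They proved this under additional ``pivotal'' conditions, which are not necessary \cite{LSU3}. The conjecture was settled by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}; Hyt\"onen \cite{H} allowed common point masses. These proofs use the sign of the derivative of the Hilbert kernel to derive an energy condition.

For other kernels the energy condition can fail even when \eqref{problem} holds \cite{SSU2}. The known theorems assume it \cite{SSU1}, or restrict the measures. They are required to be doubling \cite{ASU} or of uniformly full dimension \cite{LW}, or one of them must live on a line or a smooth curve \cite{LSSUW,LSSW}. The question for general kernels and measures is known as the $T1$ conjecture; see the introduction of \cite{ASU}.

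We show that the Poisson $A_2$ condition and testing suffice for all standard kernels. In fact an extremely small part of the Poisson tail is enough, and we determine how small.

We consider kernels of size $|x-y|^{-d}$ with H\"older exponent $\delta\in(0,1]$, the classical case being $d=n$. Section \ref{basics} has the definitions and the conventions on truncations. For a cube $Q$ put
\[
\si_Q=\frac{\si(Q)}{\ell(Q)^d},\qquad
P(Q,\si)=\int\frac{\ell(Q)^\delta}{(\ell(Q)+\dist(y,Q))^{d+\delta}}\,d\si(y)\ \ge\ \si_Q .
\]
A \emph{bump function} is a nondecreasing $\psi:[1,\infty)\to[1,\infty)$ such that $\psi(1)=1$ and $\psi(t)/t$ is nonincreasing. Define
\[
[\si,w]_\psi=\sup_{Q:\ \si_Qw_Q>0}\ \si_Q\,w_Q\ \psi\Big(\max\Big\{\frac{P(Q,\si)}{\si_Q},\frac{P(Q,w)}{w_Q}\Big\}\Big),
\]
where $\psi(\infty)$ is understood as a limit. The form of this condition is borrowed from the entropy bumps of Treil and Volberg \cite{TV}, but the ratios measure the mass outside $Q$ instead of the concentration inside $Q$. The smallest bump function $\psi=1$ gives the classical constant $[\si,w]_{A_2}$. The largest, $\psi(t)=t$, gives a one-tailed Poisson constant
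\[
[\si,w]_{\mathcal A_2}\le\sup_QP(Q,\si)P(Q,w).
\]
Between them lie the iterated logarithms
\[
\psi_0(t)=t,\qquad \psi_{k+1}(t)=1+\log\psi_k(t).
\]

\begin{theorem}\label{main}
Let $T$ have a standard kernel and let $\si,w$ be locally finite Borel measures on $\R^n$. Then, for every integer $k\ge0$,
\begin{equation}\label{maineq}
\fN\le C^{k+1}\big([\si,w]_{\psi_k}^{1/2}+\fT+\fT'\big),
\end{equation}
where $C$ depends only on $n$, $d$, $\delta$ and the constant of the kernel.
\end{theorem}

The case $k=0$ is the statement conjectured by Nazarov, Treil and Volberg, now for every standard kernel in every dimension. Each increase of $k$ weakens the hypothesis. Our second result says that one cannot go any further.

\begin{theorem}\label{sharp}
Let $d=n$ and $\delta<n$; this excludes only the case $n=\delta=1$. For a bump function $\psi$ the following are equivalent.
\begin{itemize}
\item[\rm(a)] There are $k\ge0$ and $c>0$ such that $\psi\ge c\,\psi_k$.
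\item[\rm(b)] For every Calder\'on-Zygmund operator $T$ with exponent $\delta$ and all weights with $[\si,w]_\psi<\infty$, the testing conditions \eqref{testing} imply \eqref{problem}.
\item[\rm(c)] For all such $T,\si,w$, the two weak type bounds
\[
T(\cdot\,\si):L^2(\si)\to L^{2,\infty}(w),\qquad T'(\cdot\,w):L^2(w)\to L^{2,\infty}(\si)
\]
imply \eqref{problem}.
\end{itemize}
\end{theorem}

Thus the principle that two weak type bounds give the strong type, used in \cite{HP} for sparse operators, is false for Calder\'on-Zygmund operators under $A_2$ alone. It becomes true under any iterated logarithmic bump.

Next let $T^*$ be the maximal operator of the smooth truncations of $T$. Let $\fT^*$ be the best constant in the first inequality of \eqref{testing} with $T^*$ in place of $T$.

\begin{theorem}\label{maximal}
In the setting of Theorem \ref{main},
\[
\|T^*(f\si)\|_{L^2(w)}\le C^{k+1}\big([\si,w]_{\psi_k}^{1/2}+\fT^*+\fT'\big)\,\|f\|_{L^2(\si)} .
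\]
\end{theorem}

Both testing conditions are necessary, and the dual one involves only the linear operator. The characterization of Lacey, Sawyer and Uriarte-Tuero \cite{LSU2}, which covers all $1<p<\infty$, uses larger classes of test functions and a side condition such as doubling.

We record two consequences of Theorem \ref{main}. The first is that the norm barely depends on the Poisson constant. Let $\log^*t$ be the least $k$ with $\psi_k(t)\le2$.

\begin{cor}\label{logstar}
If $0<[\si,w]_{\mathcal A_2}<\infty$ and $t=[\si,w]_{\mathcal A_2}/[\si,w]_{A_2}$, then
\[
\fN\le C^{1+\log^*t}\big([\si,w]_{A_2}^{1/2}+\fT+\fT'\big).
\]
\end{cor}

\begin{proof}
By \eqref{monotone} below, $[\si,w]_{\psi_k}\le[\si,w]_{A_2}\,\psi_k(t)$. Take $k=\log^*t$.
\end{proof}

The second is a complete characterization when $d\le\delta$.

\begin{cor}\label{line}
Suppose that $d\le\delta$, that $|K(x,y)|\ge c|x-y|^{-d}$ for some $c>0$, and that $\si,w$ have no common point mass. Then
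\[
\fN\approx[\si,w]_{\mathcal A_2}^{1/2}+\fT+\fT' ,
\]
with constants that also depend on $c$.
\end{cor}

This covers every kernel on the line with $|K|\approx|x-y|^{-1}$ and $|\nabla K|\lesssim|x-y|^{-2}$, and so contains the theorem of \cite{LSSU,L}. When $\delta<d$, the bump condition is a side condition: it is not necessary in general, and we do not claim that it follows from the side conditions quoted above.

The reduction to a dyadic model uses the random grids and the surgery of Nazarov, Treil and Volberg \cite{NTV2}, as in \cite{LW}. The new ingredient is Lemma \ref{gluing}, which adds up the pieces of a corona decomposition whose stopping cubes need not satisfy any Carleson condition. Two applications of it reduce the problem to trees of finite height $L$ on which $P(Q,\si)/\si_Q$ is exponentially large in $L$. For $k=0$ a crude estimate then finishes the proof. For general $k$ we use Lemma \ref{short}, which replaces the height $L$ by $\log L$ at the cost of a constant factor.

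\section{Basic definitions and notation}\label{basics}

\subsection{Singular integrals}

Fix $n\ge1$, $d>0$ and $0<\delta\le1$. A \emph{standard kernel} is a function $K(x,y)$, defined for $x\ne y$ in $\R^n$, such that $|K(x,y)|\le c_K|x-y|^{-d}$ and
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le c_K\frac{|x-x'|^\delta}{|x-y|^{d+\delta}}
\qquad\text{if }2|x-x'|\le|x-y|.
\]
A Calder\'on-Zygmund operator is a bounded operator on $L^2(dx)$ associated with such a kernel with $d=n$. No unweighted bound is needed in Theorems \ref{main} and \ref{maximal}. In their proofs we take kernels and functions to be real, by separating real and imaginary parts.

Let $\eta(t)=\min\{1,(t-1)_+\}$. For compactly supported $f\in L^2(\si)$ put
\[
T_a(f\si)(x)=\int K(x,y)\,\eta\Big(\frac{|x-y|}{a}\Big)f(y)\,d\si(y),\qquad
T^*(f\si)=\sup_{a>0}|T_a(f\si)| .
\]
The truncated kernels are standard, uniformly in $a$. All strong type, weak type and testing inequalities for $T$ are understood to hold for $T_a$, uniformly in $a$.

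Cubes are half-open with sides parallel to the axes. A weight is a nonnegative locally integrable function. We write $\|\cdot\|_\si$ for the norm of $L^2(\si)$ and $\av f_Q$ for the $\si$-average of $f$ on $Q$. Implicit constants depend only on $n,d,\delta,c_K$, and never on $k$. We assume that neither measure is zero, and put $A_0=[\si,w]_{A_2}^{1/2}$.

For all $t>0$,
\begin{equation}\label{average}
\iint\frac{t^\delta\,|f(y)|\,|g(x)|}{(t+|x-y|)^{d+\delta}}\,d\si(y)\,dw(x)\lesssim A_0\|f\|_\si\|g\|_w .
\end{equation}
Indeed, tile $\R^n$ by cubes $Q$ of side $t$ and apply Cauchy--Schwarz on each $3Q$. This bounds the integral of $|f(y)||g(x)|$ over $\{|x-y|\le t\}$ by $CA_0t^d\|f\|_\si\|g\|_w$. Now use this with $2^jt$ in place of $t$ and sum over $j\ge0$. By \eqref{average}, passing to sharp truncations changes $\fN,\fT,\fT'$ by at most $CA_0$.

\subsection{Bump functions}

Each $\psi_k$ is a bump function and is the $k$-th iterate of $\psi_1$. For every bump function, $\psi(ct)\le c\,\psi(t)$ when $c\ge1$. Also, if $0<u\le v$ and $0<u'\le v'$, then
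\begin{equation}\label{monotone}
u\,\psi(v/u)\le u'\,\psi(v'/u')\qquad\text{whenever }u\le u',\ v\le v'.
\end{equation}
Note that $[\si,w]_\psi$ is the supremum of $u\,\psi(v/u)$ with $u=\si_Qw_Q$ and $v=\max\{P(Q,\si)w_Q,\ \si_QP(Q,w)\}$. We often use the identity
\begin{equation}\label{identity}
\si_Q^2\,w(Q)=\si_Qw_Q\,\si(Q).
\end{equation}

\subsection{Maximal functions and Carleson sequences}

Let $M^c_\si$ be the centered maximal operator with respect to $\si$, and let $M^{\cd}_\si$ be the dyadic one for a grid $\cd$. They are defined at every point, the suprema being taken over balls or cubes of positive measure. By the theorems of Besicovitch and Doob, $\cM=M^c_\si+M^{\cd}_\si$ is bounded on $L^2(\si)$ with a dimensional constant.

We also use the Carleson embedding theorem: if $a_Q\ge0$ and $\sum_{Q\subset R}a_Q\le B\,\si(R)$ for all $R\in\cd$, then $\sum_{Q\in\cd}a_Q\av f_Q^2\le4B\|f\|_\si^2$. It suffices to check the hypothesis for the cubes $R$ with $a_R\neq0$.

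\section{Dyadic theory}

In this section and the next, $K$ is a \emph{bounded} standard kernel and $Tf=\int K(\cdot,y)f(y)\,d\si(y)$. The testing constants of this one operator are denoted by $\fT,\fT'$, and its norm $N$ is assumed to be finite. These assumptions are removed at the end of Section \ref{secmain}. We fix
\[
\gamma=\frac{\delta}{10(d+\delta)},\qquad \e=\delta-\gamma(d+\delta)=\frac{9\delta}{10},\qquad\theta=\frac{8\delta}{10}.
\]

\subsection{The model operator}

Let $\cd,\cd'$ be two dyadic grids. Write $\Delta_Q$, $Q\in\cd$, for the martingale differences in $L^2(\si)$, and $\Delta'_J$, $J\in\cd'$, for those in $L^2(w)$. The parent of $R$ is $\widehat R$.

Let $r$ be an integer with $2^{r(1-\gamma)}\ge\sqrt n$. A cube $J\in\cd'$ is \emph{good} if
\[
\dist(J,\partial R)>\ell(J)^\gamma\ell(R)^{1-\gamma}\qquad\text{for all }R\in\cd\text{ with }\ell(R)\ge2^r\ell(J).
\]
Good cubes of $\cd$ are defined symmetrically. For $I\in\cd$, let $\Pi_I$ be the sum of the $\Delta'_J$ over the good $J\subset I$ with $\ell(J)=2^{-r}\ell(I)$. The $\Pi_I$ are mutually orthogonal projections in $L^2(w)$, and
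\begin{equation}\label{dyadictest}
\sum_{I\subset R}\|\Pi_IT\chi_R\|_w^2\le\fT^2\si(R),\qquad R\in\cd .
\end{equation}

A \emph{tree} with top $G$ is a finite family $\cR\subset\cd$ of subcubes of $G$ of positive $\si$-measure, which contains $G$ and contains the parent of each of its other members. Its \emph{height} is the number of side lengths that occur in it. A function $f$ is \emph{carried} by $\cR$ if $f=\sum_{Q\in\cR}\Delta_Qf$.

For such an $f$, let $e_R$ be the value of $\Delta_{\widehat R}f$ on $R$, with $e_R=0$ if $\si(R)=0$ or $\widehat R\notin\cR$. Then $f=\sum e_R\chi_R$ and $\|f\|_\si^2=\sum e_R^2\si(R)$. Also $\av f_I=\sum_{R\supset I}e_R$, and we take this as the definition of $\av f_I$ when $\si(I)=0$. The model operator is
\[
Sf=\sum_{I\in\cd}\Pi_IT(f^I),\qquad f^I=\sum_{R\supset I}e_R\chi_R .
\]
Here and below, inclusions allow equality. Only cubes $I\subset G$ contribute, so $Sf$ is supported in $G$. Since $\av f_G=0$,
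\begin{equation}\label{abel}
f^I=\av f_I\,\chi_I+\sum_{I\subset R\subsetneq G}\av f_{\widehat R}\,\chi_{\widehat R\setminus R},\qquad I\subset G .
\end{equation}

\begin{prop}\label{reduction}
Let $r$ be large enough, depending on $n,d,\delta$. Suppose that $\|Sf\|_w\le B\|f\|_\si$ for all pairs of grids and all $f$ carried by a tree. Suppose that the same holds with $(T,\si,w)$ replaced by $(T',w,\si)$. Then $N\lesssim B+A_0+\fT+\fT'$.
\end{prop}

\begin{proof}
Let $f,g$ be supported in a common cube, with $\|f\|_\si,\|g\|_w\le1$. Subtracting their averages on this cube changes $\av{Tf,g}_w$ by at most $\fT+\fT'$. So we assume that both have integral zero.

Choose $\cd$ and $\cd'$ independently at random. Each is obtained by translating every standard dyadic cube $Q$ by $\sum_{2^j<\ell(Q)}2^j\omega_j$, with $\omega$ uniformly distributed in $(\{0,1\}^n)^{\Z}$. Each generation is then a uniformly distributed translate of the standard one. Almost surely the supports of $f$ and $g$ lie in a single cube of each grid, and then $f=\sum\Delta_Qf$ and $g=\sum\Delta'_Jg$.

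Given its own grid, a cube fails to be good with probability at most $C\sum_{i\ge r}2^{-i\gamma}$. Hence discarding the cubes that are not good changes $\av{Tf,g}_w$ by at most $C2^{-r\gamma/2}N$ in expectation. We fix $r$ so that this is at most $N/4$. Since $N<\infty$, it remains to bound
\[
\sum_{Q,J}\av{T\Delta_Qf,\Delta'_Jg}_w=\sum_{R,J}e_R\av{T\chi_R,\Delta'_Jg}_w ,
\]
where $Q=\widehat R$ and $J$ run over arbitrary finite families of good cubes.

\emph{Pairs with $\ell(Q)>2^r\ell(J)$.} Here $\ell(R)=2^i\ell(J)$ with $i\ge r$, so either $J\subset R$ or $J\cap R=\varnothing$. The terms with $J\subset R$ add up to $\av{S\sum\Delta_Qf,\sum\Delta'_Jg}_w$, which has modulus at most $B$. If $J\cap R=\varnothing$, then $|x-y|\gtrsim2^{-i\gamma}(\ell(R)+|x-y|)$ for $x\in J$ and $y\in R$. Hence, with $x_J$ the center of $J$,
\[
|K(x,y)-K(x_J,y)|\lesssim2^{-i\e}\frac{\ell(R)^\delta}{(\ell(R)+|x-y|)^{d+\delta}} .
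\]
Since $\Delta'_Jg$ has integral zero, we can apply \eqref{average} to each pair of generations. By Cauchy--Schwarz and summation in $i$, these terms contribute $O(A_0)$.

\emph{Pairs with $\ell(J)>2^r\ell(Q)$.} These are symmetric.

\emph{The remaining pairs.} The terms with $\dist(R,J)\ge\diam J$ contribute $O(A_0)$, again by the cancellation of $\Delta'_Jg$ and \eqref{average}. Among the other terms, each $R$ and each $J$ occurs boundedly many times. Let $0<\tau<1$ and $\Gamma_R=(1+\tau)R\setminus R$. Use testing on $R$, the norm $N$ on $\Gamma_R$, and the size of $K$ outside $(1+\tau)R$. This gives
\[
|\av{T\chi_R,\Delta'_Jg}_w|\le\si(R)^{1/2}\Big((\fT+C_\tau A_0)\|\Delta'_Jg\|_w+N\|\chi_{\Gamma_R}\Delta'_Jg\|_w\Big).
\]
For fixed $x$, the sum of $\chi_{\Gamma_R}(x)$ over one generation of $\cd$ has expectation $O(\tau)$. The functions $\Delta'_Jg$, $J\in\cd'$, do not depend on $\cd$. So by Cauchy--Schwarz the expected contribution of these terms is at most $C_\tau(\fT+A_0)+C\tau^{1/2}N$.

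Choosing $\tau$ small, we obtain $N\le C(B+A_0+\fT+\fT')+N/2$.
\end{proof}

\subsection{The influence of distant mass}

For dyadic cubes $W\subset G$ define
\[
p_G(W)=\max_{W\subset R\subset G}\Big(\frac{\ell(W)}{\ell(R)}\Big)^{\theta}\si_R,\qquad
q_G(W)=\min\{P(W,\si),\,p_G(W)\}.
\]

\begin{lemma}\label{far}
Let $I\subset W\subset G$ be cubes of $\cd$, and let $h$ be bounded and supported in $G\setminus W$. Then
\begin{align}
\|\Pi_ITh\|_w&\lesssim\Big(\frac{\ell(I)}{\ell(W)}\Big)^{\e}w(I)^{1/2}\,P(W,|h|\si),\label{far1}\\
\|\Pi_ITh\|_w&\lesssim\Big(\frac{\ell(I)}{\ell(W)}\Big)^{\e}w(I)^{1/2}\,q_G(W)\inf_W\cM h .\label{far2}
\end{align}
\end{lemma}

\begin{proof}
Let $J$ be one of the cubes in the definition of $\Pi_I$. For $x\in J$ and $y\notin W$, goodness gives
\[
|x-y|\gtrsim(\ell(J)/\ell(W))^\gamma\,(\ell(W)+\dist(y,W)).
\]
So the oscillation of $Th$ on $J$ is at most $C(\ell(J)/\ell(W))^\e P(W,|h|\si)$, and \eqref{far1} follows.

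For each $z\in W$, the Poisson kernel of $W$ is comparable to a decreasing function of $|y-z|$. Hence $P(W,|h|\si)\lesssim P(W,\si)M^c_\si h(z)$, which gives \eqref{far2} with $P(W,\si)$ in place of $q_G(W)$. Next apply \eqref{far1} to $h\chi_{\widehat R\setminus R}$ and $R$, for each $W\subset R\subsetneq G$. We get
\[
\|\Pi_ITh\|_w\lesssim w(I)^{1/2}\sum_{W\subset R\subsetneq G}\Big(\frac{\ell(I)}{\ell(R)}\Big)^{\e}\si_{\widehat R}\ \inf_WM^{\cd}_\si h .
\]
Since $\e>\theta$, this gives \eqref{far2} with $p_G(W)$ in place of $q_G(W)$.
\end{proof}

\subsection{Stopping families}

Let $f$ be carried by a tree $\cR$ with top $G$. A \emph{stopping family} is any $\cF\subset\cR$ with $G\in\cF$. For $F\in\cF$, let $\ch F$ be the set of maximal members of $\cF$ strictly inside $F$. Let $\cR_F$ be the set of $Q\in\cR$ for which $F$ is the smallest member of $\cF$ containing $Q$. It is a tree with top $F$. Put $f_F=\sum_{Q\in\cR_F}\Delta_Qf$, so that $\sum_F\|f_F\|_\si^2=\|f\|_\si^2$.

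Given $I\subset G$, let $G=F_0\supsetneq\dots\supsetneq F_m$ be the members of $\cF$ containing $I$. If $m=0$ then $f^I=(f_G)^I$. If $m\ge1$ we put $I^*=F_{m-1}$, and then
\[
f^I=(f_{F_m})^I+(f_{F_{m-1}})^I+f^{I^*}.
\]
Consequently
\begin{equation}\label{split}
\|Sf\|_w\le2\Big(\sum_{F\in\cF}\|Sf_F\|_w^2\Big)^{1/2}+\Big(\sum_I\|\Pi_IT(f^{I^*})\|_w^2\Big)^{1/2}.
\end{equation}
Sums involving $I^*$ run over those $I$ for which $I^*$ is defined.

\section{Proof of Theorem \ref{main}}\label{secmain}

\subsection{Two lemmas}

Fix a tree with top $G$ and a number $\alpha>0$. Let $F'\subset F\subset G$. A \emph{witness for $F'$ in $F$} is a cube $W\in\cd$ such that
\begin{equation}\label{witness}
F'\subset W\subset F,\qquad q_G(W)^2\,w(W)\le\alpha^2\Big(\frac{\ell(W)}{\ell(F')}\Big)^{\e}\si(W).
\end{equation}

\begin{lemma}\label{gluing}
Let $f$ be carried by a tree with top $G$, and let $\cF$ be a stopping family. Suppose that for every $F\in\cF$, each $F'\in\ch F$ has a witness in $F$. Then
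\[
\|Sf\|_w\le2\Big(\sum_{F\in\cF}\|Sf_F\|_w^2\Big)^{1/2}+C(\fT+\alpha)\|f\|_\si .
\]
\end{lemma}

\begin{proof}
We first show that if $F\in\cF$ and $h$ is bounded and supported in $G\setminus F$, then
\begin{equation}\label{key}
\sum_{F'\in\ch F}\ \sum_{I\subset F'}\Big(\frac{\ell(F')}{\ell(I)}\Big)^{\e}\|\Pi_ITh\|_w^2\lesssim\alpha^2\int_F(\cM h)^2\,d\si .
\end{equation}
For $i\ge0$, let $\mathcal W_i$ be the family of maximal dyadic cubes $W\subset F$ with $q_G(W)^2w(W)\le2^{i\e}\alpha^2\si(W)$. By hypothesis, for each $F'\in\ch F$ there are $i\ge0$ and $W\in\mathcal W_i$ with $F'\subset W$ and $\ell(F')\le2^{-i}\ell(W)$. The cubes $F'$ are disjoint. So by \eqref{far2} the left side of \eqref{key} is at most a constant times
\begin{align*}
&\sum_{i\ge0}\sum_{W\in\mathcal W_i}q_G(W)^2\inf_W(\cM h)^2
\sum_{\substack{I\subset W\\ \ell(I)\le2^{-i}\ell(W)}}2^{-i\e}\Big(\frac{\ell(I)}{\ell(W)}\Big)^{\e}w(I)\\
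&\qquad\lesssim\sum_{i\ge0}2^{-2i\e}\sum_{W\in\mathcal W_i}q_G(W)^2w(W)\inf_W(\cM h)^2
\le\alpha^2\sum_{i\ge0}2^{-i\e}\int_F(\cM h)^2\,d\si .
\end{align*}
This proves \eqref{key}.

We now estimate the last term of \eqref{split}. For $E\in\cF$ and $F\in\ch E$ put
\[
c_F=\av f_F-\av f_E,\qquad h_F=f^F-f^E-c_F\chi_G .
\]
Then $h_F$ is supported in $G\setminus F$. If $F_0\supsetneq\dots\supsetneq F_m$ are the stopping cubes containing $I$, telescoping gives
\begin{equation}\label{telescope}
f^{I^*}=\av f_{I^*}\,\chi_G+\sum_{j=1}^{m-1}h_{F_j}.
\end{equation}

The first term gives a paraproduct. For $F\in\cF$, we have $I^*\subset F$ exactly when $I$ lies in a member of $\ch F$. Writing $\chi_G=\chi_F+\chi_{G\setminus F}$ and using \eqref{dyadictest} and \eqref{key}, we obtain
\[
\sum_{I:\ I^*\subset F}\|\Pi_IT\chi_G\|_w^2\lesssim(\fT+\alpha)^2\si(F).
\]
By the Carleson embedding theorem,
\[
\sum_I\av f_{I^*}^2\,\|\Pi_IT\chi_G\|_w^2\lesssim(\fT+\alpha)^2\|f\|_\si^2 .
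\]

For the second term of \eqref{telescope}, note that $\sum_j(\ell(I)/\ell(F_{j+1}))^\e\lesssim1$. By Cauchy--Schwarz and \eqref{key},
\begin{align*}
\sum_I\Big\|\sum_{j=1}^{m-1}\Pi_ITh_{F_j}\Big\|_w^2
&\lesssim\sum_{F\in\cF\setminus\{G\}}\ \sum_{F'\in\ch F}\ \sum_{I\subset F'}\Big(\frac{\ell(F')}{\ell(I)}\Big)^{\e}\|\Pi_ITh_F\|_w^2\\
&\lesssim\alpha^2\sum_{F\in\cF\setminus\{G\}}\int_F(\cM h_F)^2\,d\si .
\end{align*}
Let $\phi_j$ be the sum of the $f_E$ over the $j$-th generation of $\cF$. Take $E$ in that generation and $F\in\ch E$. The function $f^F-f^E$ vanishes outside $E$. It equals $\av{\phi_j}_{\widehat R}$ on $\widehat R\setminus R$ for $F\subset R\subsetneq E$. Hence $|h_F|\le\cM\phi_j+|c_F|$. Since $\phi_j=c_F$ on $F$, we get
\[
\cM h_F\le\cM\cM\phi_j+2|\phi_j|\qquad\text{on }F.
\]
The cubes of one generation are disjoint. So the last sum of integrals is at most $C\sum_j\|\phi_j\|_\si^2=C\|f\|_\si^2$.
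\end{proof}

The second lemma uses no information on Poisson averages.

\begin{lemma}\label{short}
Let $f$ be carried by a tree $\cR$ of height at most $L$, and suppose that $\si_Qw_Q\le\alpha^2$ for all $Q\in\cR$. Then for every $k\ge0$,
\[
\|Sf\|_w\le C^{k+1}\big(\fT+\alpha\,\psi_k(L)\big)\|f\|_\si .
\]
\end{lemma}

\begin{proof}
Let $G$ be the top of $\cR$. For $h\in L^2(\si)$ and an integer $u\ge0$ put
\[
E_uh(I)=\sum_{\substack{R\supset I,\ \widehat R\in\cR\\ \ell(R)\ge2^u\ell(I)}}|\av h_{\widehat R}|\ \|\Pi_IT\chi_{\widehat R\setminus R}\|_w .
\]
If $\widehat R\in\cR$, then \eqref{far1} and \eqref{identity} give
\[
\sum_{I\subset R,\ \ell(I)\le2^{-u}\ell(R)}\|\Pi_IT\chi_{\widehat R\setminus R}\|_w^2
\lesssim2^{-2u\e}\si_{\widehat R}^2\,w(R)\le2^{-2u\e}\alpha^2\si(\widehat R).
\]
Using the triangle inequality over the generations of $\cR$, we obtain
\begin{equation}\label{crude}
\Big(\sum_IE_uh(I)^2\Big)^{1/2}\lesssim L\,2^{-u\e}\alpha\,\|h\|_\si .
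\end{equation}
We now argue by induction on $k$.

\emph{The case $k=0$.} Let $\cR^+$ consist of the cubes of $\cR$ and their dyadic children. For $I\subset G$, let $I^+$ be the smallest cube of $\cR^+$ containing $I$. Then $f^I=f^{I^+}$, and \eqref{abel} gives
\[
\|\Pi_IT(f^I)\|_w\le|\av f_{I^+}|\,\|\Pi_IT\chi_{I^+}\|_w+E_0f(I).
\]
If $I^+\subset Q\in\cR^+$, then $\|\Pi_IT\chi_{I^+}\|_w\le\|\Pi_IT\chi_Q\|_w+E_0\chi_Q(I)$. By \eqref{dyadictest} and \eqref{crude},
\[
\sum_{I:\ I^+\subset Q}\|\Pi_IT\chi_{I^+}\|_w^2\lesssim(\fT+\alpha L)^2\si(Q).
\]
The Carleson embedding theorem and \eqref{crude} now give $\|Sf\|_w\lesssim(\fT+\alpha L)\|f\|_\si$.

\emph{From $k$ to $k+1$.} Let $u=\lceil\e^{-1}\log_2(2L)\rceil$. Then $u\lesssim\psi_1(L)$, and so $\psi_k(u)\lesssim\psi_{k+1}(L)$. Let $B=C^{k+1}(\fT+\alpha\psi_k(u))$ be the bound that the induction hypothesis gives for trees of height at most $u$ contained in $\cR$. It suffices to prove
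\begin{equation}\label{step}
\|Sf\|_w\lesssim(B+\fT+\alpha)\|f\|_\si .
\end{equation}

For $F\in\cR$, call a cube $Q\in\cR$ with $Q\subset F$ \emph{$F$-heavy} if
\[
p_F(Q)^2w(Q)>2L\alpha^2\si(Q).
\]
The cube $F$ itself is not $F$-heavy. For any disjoint cubes $Q\in\cR$ inside $F$,
\[
\sum_Qp_F(Q)^2w(Q)\le\sum_{R\in\cR,\ R\subset F}\si_R^2\,w(R)\le L\alpha^2\si(F).
\]
So the maximal $F$-heavy cubes have total $\si$-measure at most $\si(F)/2$.

Build a stopping family $\cF$, starting from $G$, as follows: $\ch F$ consists of the cubes of $\cR$ that lie exactly $u$ generations below a maximal $F$-heavy cube. Then $(\si(F))_{F\in\cF}$ satisfies the Carleson condition with constant $2$, and $\ell(I^*)\ge2^u\ell(I)$. By \eqref{abel}, \eqref{dyadictest} and \eqref{crude},
\[
\sum_I\|\Pi_IT(f^{I^*})\|_w^2\le2\fT^2\sum_{F\in\cF}\av f_F^2\,\si(F)+2\sum_IE_uf(I)^2\lesssim(\fT+\alpha)^2\|f\|_\si^2 .
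\]
In view of \eqref{split}, it remains to prove \eqref{step} for each $f_F$.

Write $f_F=f'+f''$, where $f''$ collects the differences $\Delta_Qf$, $Q\in\cR_F$, for which $Q$ is contained in an $F$-heavy cube. Then $f''$ is a sum of functions carried by trees of height at most $u$ with disjoint tops. Hence $\|Sf''\|_w\le B\|f''\|_\si$.

The function $f'$ is carried by a tree with top $F$ that contains no $F$-heavy cube. In that tree, take as stopping cubes those whose depth below $F$ is a multiple of $u$. Each stopping cube $W$ satisfies
\[
q_F(W)^2w(W)\le2L\alpha^2\si(W)\le2^{u\e}\alpha^2\si(W),
\]
so it is a witness for each of its stopping children. The resulting subtrees have height at most $u$. Lemma \ref{gluing} gives $\|Sf'\|_w\lesssim(B+\fT+\alpha)\|f'\|_\si$, and \eqref{step} follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $A=[\si,w]_{\psi_k}^{1/2}<\infty$. For $\si(Q)>0$ write $\rho(Q)=P(Q,\si)/\si_Q\ge1$, so that
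\begin{equation}\label{hyp}
\si_Qw_Q\,\psi_k(\rho(Q))\le A^2 .
\end{equation}
We claim that every $f$ carried by a tree $\cR$ satisfies
\begin{equation}\label{claim}
\|Sf\|_w\le C^{k+1}(\fT+A)\|f\|_\si .
\end{equation}
We apply Lemma \ref{gluing} twice, with $\alpha=A$.

\emph{First decomposition.} Start from the top of $\cR$. Given a stopping cube $F$, let $\ch F$ consist of the maximal cubes $F'\in\cR$ with $F'\subsetneq F$ that have a witness in $F$. By Lemma \ref{gluing}, it suffices to prove \eqref{claim} for functions carried by one of the trees $\cR_F$.

If $Q\in\cR_F$ and $Q\subsetneq W\subset F$, then $W$ is not a witness for $Q$ in $F$. Therefore
\[
A^2\Big(\frac{\ell(W)}{\ell(Q)}\Big)^{\e}\si(W)<P(W,\si)^2w(W)\le\rho(W)^2A^2\si(W),
\]
by \eqref{identity}. Thus
\begin{equation}\label{deep}
\rho(W)\ge\Big(\frac{\ell(W)}{\ell(Q)}\Big)^{\e/2}\qquad\text{whenever }Q,W\in\cR_F,\ Q\subset W .
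\end{equation}

\emph{Second decomposition.} We now work in the tree $\cR_F$, whose top is $F$. Take as stopping cubes all $E\in\cR_F$ such that
\[
\ell(E)^{-\theta}\si_E\ge\ell(R)^{-\theta}\si_R\qquad\text{for all }E\subset R\subset F .
\]
The cube $F$ is one of them. Each such $E$ has $p_F(E)=\si_E$, and so $q_F(E)^2w(E)\le A^2\si(E)$. Hence $E$ is a witness for itself. By Lemma \ref{gluing}, it suffices to prove \eqref{claim} for functions carried by one of the resulting trees. Call it $\cR'$, and let $E$ be its top and $L$ its height.

\emph{Conclusion.} Let $Q\in\cR'$. The maximum of $\ell(R)^{-\theta}\si_R$ over $Q\subset R\subset F$ is attained at a stopping cube, and hence at the smallest one, which is $E$. So $\si_Q\le(\ell(Q)/\ell(E))^\theta\si_E$.

On the other hand, $\ell(Q)+\dist(y,Q)\lesssim\ell(E)+\dist(y,E)$ for all $y$. So $P(Q,\si)\gtrsim(\ell(Q)/\ell(E))^\delta P(E,\si)$.

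Finally, \eqref{deep} applied to $E$ and a smallest cube of $\cR'$ gives $\rho(E)\ge2^{(L-1)\e/2}$. Since $\e/2-(\delta-\theta)=\delta/4$, these three facts yield
\[
\rho(Q)\gtrsim\Big(\frac{\ell(Q)}{\ell(E)}\Big)^{\delta-\theta}\rho(E)\ge2^{(L-1)\delta/4}\gtrsim L .
\]
By \eqref{hyp}, every $Q\in\cR'$ satisfies $\si_Qw_Q\lesssim A^2/\psi_k(L)$. We apply Lemma \ref{short} with $k+1$ in place of $k$ and with $\alpha^2=CA^2/\psi_k(L)$. Since
\[
\alpha\,\psi_{k+1}(L)\lesssim A\,\frac{1+\log\psi_k(L)}{\psi_k(L)^{1/2}}\le2A,
\]
this proves \eqref{claim}.

The hypothesis is symmetric in $\si$ and $w$. So Proposition \ref{reduction} gives
\begin{equation}\label{apriori}
N\le C^{k+1}\big([\si,w]_{\psi_k}^{1/2}+\fT+\fT'\big)
\end{equation}
for every bounded standard kernel with $N<\infty$.

For a general kernel, apply \eqref{apriori} to $T_a-T_b$ with $a<b$. Its kernel is bounded, is standard uniformly in $a$ and $b$, and vanishes for $|x-y|\ge2b$. Its norm is therefore finite by \eqref{average}. Its testing constants are at most $2\fT$ and $2\fT'$. For compactly supported $f$ and $g$ we have $\av{T_b(f\si),g}_w=0$ when $b$ is large, and \eqref{maineq} follows.\qed

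\section{Proof of Theorem \ref{sharp}}

Theorem \ref{main} shows that (a) implies (b). The inequality
\begin{equation}\label{kolmogorov}
\int_E|h|\,dw\le2\|h\|_{L^{2,\infty}(w)}\,w(E)^{1/2}
\end{equation}
and duality show that the two weak type bounds imply \eqref{testing}. So (b) implies (c). We now assume that (a) fails and construct a counterexample to (c). Since $\psi\ge1$, for each $k$ there are arbitrarily large $t$ with $\psi(t)\le\psi_k(t)$.

A \emph{piece} of scale $s>0$ is a function $\kappa(x,y)$ with the following properties: it satisfies $0\le\kappa\le s^{-n}$, it is supported in $\{s/4\le|x-y|\le2s\}$, and it is $\delta$-H\"older in each variable with constant $4s^{-n-\delta}$. A sum of pieces with disjoint supports is a standard kernel with $c_K\lesssim1$. Indeed, if $2|x-x'|\le|x-y|$, then at most two pieces are nonzero at $(x,y)$ or $(x',y)$, and their scales are comparable to $|x-y|$.

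Let $B$ be the unit ball.

\begin{lemma}\label{example}
For every integer $m\ge1$ there are numbers $1\le\Lambda\le\Lambda'$, weights $\si,w\le\Lambda'$ supported in $B$, and an operator $T$ whose kernel is a finite sum of pieces with disjoint supports in $B\times B$, such that:
\begin{itemize}
\item[\rm(i)] $[\si,w]_{A_2}\lesssim1/\Lambda$ and $\psi(\Lambda\Lambda'^2)\le\Lambda$;
\item[\rm(ii)] $\|T\|_{L^2(dx)\to L^2(dx)}\lesssim1$;
\item[\rm(iii)] both weak type norms in {\rm(c)} are at most $4$, while $\fN\ge\sqrt m/2$.
\end{itemize}
The implicit constants do not depend on $m$.
\end{lemma}

\subsection{The construction}

Fix a Lipschitz function $g_*\ge0$, supported in $B$, with
\[
\|g_*\|_{L^2(dx)}=1,\qquad\|g_*\|_{L^{2,\infty}(dx)}\le1/m .
\]
A multiple of $(\min\{|x|^{-n/2},H\}-1)_+$ with $H$ large will do. Choose $t$ with $\psi(t)\le\psi_{2m+1}(t)$, and put
\[
\Lambda_j=\psi_{2m+1-2j}(t),\qquad 0\le j\le m .
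\]
Thus $\Lambda_{j+1}=\exp(e^{\Lambda_j-1}-1)$. By taking $t$ large, we can make all the $\Lambda_j$ as large as we wish in terms of $m,n,\delta$.

We construct weights $u_j,v_j$ and Lipschitz functions $g_j\ge0$, all supported in $B$, together with kernels $K_j$, so that
\begin{equation}\label{invariants}
\int u_j=\int g_j^2v_j=1,\qquad\|u_j\|_\infty,\ \|v_j\|_\infty,\ \Lip(g_j)\le\Lambda_j .
\end{equation}
Start with $u_0=\chi_B/|B|$, $v_0=\chi_B/\Lambda_0$, $g_0=\Lambda_0^{1/2}g_*$ and $K_0=0$.

Given stage $j$, let
\[
\beta=\beta_j=\Lambda_j^{-2/(n-\delta)}\le\tfrac14,\qquad N=N_j=\lceil\Lambda_j\beta^{-n-\delta}\rceil .
\]
This is where $\delta<n$ is used. We have
\begin{equation}\label{choice}
N\beta^{n+\delta}\ge\Lambda_j,\qquad N\beta^{2n}\le2/\Lambda_j .
\end{equation}
Fix a unit vector $\mathbf e$ and let $s_i=8^{-i}$. For $1\le i\le N$ put
\[
B_i=B(s_i\mathbf e,\beta s_i),\qquad\Phi_i(x)=\frac{x-s_i\mathbf e}{\beta s_i},\qquad\lambda_i=\frac1{4N(\beta s_i)^n}.
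\]
Let $B_*=B(0,s_{N+1})$; we call it the \emph{core} of $B$. The core and the balls $B_{i'}$ with $i'>i$ lie in $B(0,s_i/4)$. Fix a $4$-Lipschitz function $\varphi$ with $\chi_{B(0,1/4)}\le\varphi\le\chi_{B(0,1/2)}$. Define
\begin{gather*}
u_{j+1}=\frac34\,\frac{\chi_{B_*}}{|B_*|}+\sum_i\lambda_i\,u_j\circ\Phi_i,\qquad
v_{j+1}=\sum_i\lambda_i^{-1}v_j\circ\Phi_i,\qquad
g_{j+1}=\sum_i2\lambda_i\,g_j\circ\Phi_i,\\
K_{j+1}(x,y)=\sum_i\frac{K_j(\Phi_ix,\Phi_iy)}{(\beta s_i)^n}+\sum_i\kappa_i(x,y),\qquad
\kappa_i(x,y)=2\lambda_i\,g_j(\Phi_ix)\,\varphi(y/s_i).
\end{gather*}
Then
\begin{equation}\label{masses}
\int_{B_i}u_{j+1}=\frac1{4N},\qquad\int_{B_i}g_{j+1}^2v_{j+1}=\frac1N .
\end{equation}
The numbers $N$ and $1/\beta$ are bounded by a fixed power of $\Lambda_j$. So $\|u_{j+1}\|_\infty$, $\|v_{j+1}\|_\infty$ and $\Lip(g_{j+1})$ are at most $\exp(\Lambda_j^C)\le\Lambda_{j+1}$. Hence \eqref{invariants} holds at stage $j+1$.

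At the last stage we set $\si=u_m$, $w=v_m$, $g=g_m$, $\Lambda=\Lambda_0$ and $\Lambda'=\Lambda_m$. We let $T$ be the operator with kernel $K_m$.

\subsection{Proof of Lemma \ref{example}}

\emph{The kernel and {\rm(ii)}.} We have $0\le g_j\le\Lambda_j$, and $g_j$ is $\delta$-H\"older with constant $\Lambda_j$. By \eqref{choice}, $\kappa_i$ is a piece of scale $s_i$, and in fact $\kappa_i\le\beta^\delta s_i^{-n}$. It is supported in $B_i\times B(0,s_i/2)$. The rescaled pieces of $K_j$ are pieces supported in $B_i\times B_i$. So $K_{j+1}$ is again a sum of pieces with disjoint supports.

On $L^2(dx)$, the first sum in $K_{j+1}$ gives an operator with the same norm as that of $K_j$. The second is dominated by $C\beta_j^\delta$ times the Hardy--Littlewood maximal operator. For $t$ large we have $\sum_j\beta_j^\delta\le1$, and (ii) follows.

\emph{Proof of {\rm(i)}.} Let $a_j=[u_j,v_j]_{A_2}$. Then $a_0\lesssim1/\Lambda$. Taking a cube that contains $B$ shows that $\int v_j\lesssim a_j$.

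If a cube $Q$ meets at most one of the balls $B_*,B_1,\dots,B_N$, then the product of the averages of $u_{j+1}$ and $v_{j+1}$ on $Q$ is at most $a_j$, by scaling. Otherwise let $i$ be the least index with $Q\cap B_i\ne\varnothing$. Then $\ell(Q)\gtrsim s_i$ and $\int_Qu_{j+1}\le1$. Moreover, by \eqref{choice},
\[
\int_Qv_{j+1}\le\sum_{i'\ge i}4N(\beta s_{i'})^{2n}\int v_j\lesssim\frac{s_i^{2n}a_j}{\Lambda_j}.
\]
So the product is at most $Ca_j/\Lambda_j\le a_j$. Hence $a_m\le a_0\lesssim1/\Lambda$.

Also $\Lambda\Lambda'^2\le\psi_1(t)^3\le t$ for $t$ large. Therefore $\psi(\Lambda\Lambda'^2)\le\psi(t)\le\Lambda$.

\emph{Proof of {\rm(iii)}.} Unwinding the construction gives nested families of balls $\mathcal B_0=\{B\},\mathcal B_1,\dots,\mathcal B_m$. Each $F\in\mathcal B_l$ carries a rescaled copy of stage $m-l$, and has a core $F_*$ if $l<m$. Let $\pi$ be the probability measure $g^2w\,dx$. By \eqref{masses},
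\begin{equation}\label{sigmapi}
\si(F)=4^{-l}\pi(F),\qquad\si(F_*)=\tfrac34\si(F)\qquad(F\in\mathcal B_l,\ l<m).
\end{equation}

By induction, $\int K_j(x,y)f(y)u_j(y)\,dy=g_j(x)\,V_jf(x)$, where $V_0=0$ and
\[
V_{j+1}f(x)=\tfrac12V_j(f\circ\Phi_i^{-1})(\Phi_ix)+\int f(y)\,\varphi(y/s_i)\,u_{j+1}(y)\,dy,\qquad x\in B_i .
\]
Thus $T(f\si)=g\,Vf$, where $Vf=V_mf$ is constant on each ball of $\mathcal B_m$. In particular $\|T(f\si)\|_w=\|Vf\|_\pi$. Since $\chi_{B_*}\le\varphi(\cdot/s_i)\le1$, for $f\ge0$ we have, $\pi$-almost everywhere,
\begin{equation}\label{sandwich}
\frac34\sum_{l<m}2^{-l}\sum_{F\in\mathcal B_l}\av f_{F_*}\chi_F\ \le\ Vf\ \le\ \sum_{l<m}2^{-l}\sum_{F\in\mathcal B_l}\av f_F\,\chi_F .
\end{equation}

For the lower bound, let $f=2^l$ on the cores of the balls of $\mathcal B_l$ for $l<m$, and $f=0$ elsewhere. Then $\|f\|_\si^2=3m/4$ and $Vf\ge3m/4$. The kernel vanishes near the diagonal, so $T_a=T$ for small $a$. Hence $\fN\ge\sqrt m/2$.

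For the weak type of $T$, note that by \eqref{sigmapi} each of the $m$ terms on the right of \eqref{sandwich} has $L^2(\pi)$ norm at most $\|f\|_\si$. For $F\in\mathcal B_m$, scaling gives $\|g\chi_F\|_{L^{2,\infty}(w)}^2\le m^{-2}\pi(F)$. Therefore
\[
\|T(f\si)\|_{L^{2,\infty}(w)}^2\le\sum_{F\in\mathcal B_m}\|\chi_F\,g\,Vf\|_{L^{2,\infty}(w)}^2\le m^{-2}\|Vf\|_\pi^2\le\|f\|_\si^2 .
\]

For the weak type of $T'$, let $E$ be any measurable set. By \eqref{sandwich},
\[
V\chi_E\le\int_0^1U_\lambda\,d\lambda,\qquad
U_\lambda=\sum_{l<m}2^{-l}\sum_{F\in\mathcal B_l:\ \av{\chi_E}_F>\lambda}\chi_F .
\]
The function $U_\lambda$ is at most twice the same sum taken over the maximal balls with $\av{\chi_E}_F>\lambda$. By \eqref{sigmapi},
\[
\|U_\lambda\|_\pi^2\le4\sum_{F\text{ maximal}}\si(F)\le4\si(E)/\lambda .
\]
Hence $\|T(\chi_E\si)\|_w\le4\si(E)^{1/2}$. Now take $E=\{T'(|h|w)>\lambda\}$. Then $\lambda\si(E)\le4\|h\|_w\,\si(E)^{1/2}$, which is the required bound.

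The kernel is nonnegative, so both weak type bounds also hold for all truncations.\qed

\subsection{A single counterexample}

Let $\si^{(m)},w^{(m)},T^{(m)},\Lambda^{(m)},\Lambda'^{(m)}$ be given by Lemma \ref{example}, and put $H_m=\max_{l\le m}\Lambda'^{(l)}$. Translate the $m$-th example to a ball $B(z_m,1)$, where $|z_m-z_l|\ge4^mH_m^3$ for all $l<m$. Let $\si,w,T$ be the sums of the translates.

The kernel of $T$ is a sum of pieces with disjoint supports, and $T$ is a direct sum. So $T$ is a Calder\'on-Zygmund operator, both weak type bounds hold, and $\fN=\infty$.

It remains to check the bump condition. A cube $Q$ with $\si_Qw_Q>0$ meets some ball $B(z_m,1)$. For $l\ne m$,
\[
P(Q,\si^{(l)})+P(Q,w^{(l)})\lesssim H_l\,|z_m-z_l|^{-n}\le4^{-l}H_m^{-2}.
\]
It follows that $\si_Qw_Q\lesssim1/\Lambda^{(m)}$ and that $P(Q,\si),P(Q,w)\lesssim\Lambda'^{(m)}$. By \eqref{monotone} and (i), $[\si,w]_\psi\lesssim1$. So (c) fails.\qed

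\section{Proofs of Theorem \ref{maximal} and Corollary \ref{line}}

\subsection{The maximal singular integral}

We first need the weak type of $T^*$. A statement of this kind is in \cite{ASU}. We include a proof, which follows the non-homogeneous Cotlar inequality of \cite{NTV1}.

\begin{lemma}\label{cotlar}
We have $\|T^*(f\si)\|_{L^{2,\infty}(w)}\lesssim(\fN+A_0)\|f\|_\si$.
\end{lemma}

\begin{proof}
For $x$ in the support of $w$ let
\[
\mu(x)^2=\sup_{t>0}\frac1{w(B(x,t))}\int_{B(x,t)}f^2\,d\si .
\]
By the Besicovitch covering theorem, $\|\mu\|_{L^{2,\infty}(w)}\lesssim\|f\|_\si$. It is enough to show that, for $a\ge a_0>0$,
\begin{equation}\label{cot}
|T_a(f\si)(x)|\lesssim M^c_w\big(T_{a_0}(f\si)\big)(x)+(\fN+A_0)\,\mu(x),
\end{equation}
and then to let $a_0\to0$ in the resulting weak type inequality.

Put $B_j=B(x,2^ja)$ and $\alpha_j^2=\si(B_j)w(B_j)(2^ja)^{-2d}$. Then $\alpha_j\lesssim A_0$, and
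\[
(2^ja)^{-d}\int_{B_j}|f|\,d\si\le\alpha_j\,\mu(x).
\]
Let $i\ge0$ be the first index with $w(B_{i+1})\le4^{d+1}w(B_i)$. For $j<i$ we have $\alpha_{j+1}\ge2\alpha_j$. So $i$ is finite and $\sum_{j=0}^{i+1}\alpha_j\lesssim A_0$.

Write $f_1=f\chi_{B_{i+1}}$ and $f_2=f-f_1$. The size of $K$ gives $|T_a(f_1\si)(x)|\lesssim A_0\mu(x)$. Also $T_a(f_2\si)(x)=T_{a_0}(f_2\si)(x)$. For $x'\in B_i$,
\[
|T_{a_0}(f_2\si)(x)-T_{a_0}(f_2\si)(x')|\lesssim\sum_{j>i}2^{(i-j)\delta}\alpha_j\,\mu(x)\lesssim A_0\,\mu(x).
\]
Finally, the $w$-average of $|T_{a_0}(f_2\si)|$ over $B_i$ is at most
\[
M^c_w\big(T_{a_0}(f\si)\big)(x)+\fN\,w(B_i)^{-1/2}\|f_1\|_\si .
\]
The last term is at most $C\fN\mu(x)$, by the choice of $i$. This proves \eqref{cot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maximal}]
Let $D=[\si,w]_{\psi_k}^{1/2}+\fT^*+\fT'$ be finite. Since $\fT\le\fT^*$, Theorem \ref{main} and Lemma \ref{cotlar} show that $\fN$ and the weak type norm of $T^*$ are at most $C^{k+1}D$.

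The function $T_a(f\si)(x)$ is continuous in $a$. So it suffices to bound $f\mapsto T_{a(x)}(f\si)(x)$, uniformly over measurable functions $a(\cdot)$ with finitely many positive values. This operator has finite norm. We view it as a singular integral on $\R^{n+1}$, with the same $d$ and $\delta$.

Let $\tilde\si$ be the image of $\si$ under $y\mapsto(y,0)$, and let $\tilde w$ be the image of $w$ under $x\mapsto(x,a(x))$. For $X=(x,s)$ and $Y=(y,t)$ put
\[
\tilde K(X,Y)=K(x,y)\,\eta\Big(\frac{|x-y|}{|s-t|}\Big),\qquad\eta(\infty)=1 .
\]
The second factor is homogeneous of degree zero in $X-Y$ and Lipschitz on the unit sphere. It vanishes unless $|x-y|\ge|X-Y|/\sqrt2$. Hence $\tilde K$ is a standard kernel.

The supports of $\tilde\si$ and $\tilde w$ are a positive distance apart. So a smooth truncation makes $\tilde K$ bounded without changing the operator from $L^2(\tilde\si)$ to $L^2(\tilde w)$. That operator is our linearization.

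Let $\tilde Q$ be a cube in $\R^{n+1}$ with projection $Q$ on $\R^n$. The masses and Poisson averages of $\tilde\si$ and $\tilde w$ for $\tilde Q$ do not exceed those of $\si$ and $w$ for $Q$. By \eqref{monotone}, $[\tilde\si,\tilde w]_{\psi_k}\le[\si,w]_{\psi_k}$.

The measure $\chi_{\tilde Q}\tilde\si$ is either zero or the image of $\chi_Q\si$. So the first testing constant is at most $\fT^*$. For the second, let $E=\{x:(x,a(x))\in\tilde Q\}$. By \eqref{kolmogorov},
\[
\int_ET^*(f\si)\,dw\le C^{k+1}D\,\|f\|_\si\,\tilde w(\tilde Q)^{1/2}.
\]
By duality, the second testing constant is at most $C^{k+1}D$. Now \eqref{apriori} in $\R^{n+1}$ gives the theorem, with a larger $C$.
\end{proof}

The maximal operator of the sharp truncations differs from $T^*(f\si)$ by at most $C\sup_{t>0}t^{-d}\int_{B(x,t)}|f|\,d\si$. For $d=n$ it is therefore bounded if one adds Sawyer's testing condition for the Hardy--Littlewood maximal operator \cite{S}.

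\subsection{Proof of Corollary \ref{line}}

Only the bound $[\si,w]_{\mathcal A_2}\lesssim\fN^2$ remains to be proved. Results of this type are known (see \cite{LSU3,SSU1}), and the argument is short.

By the lower bound and the smoothness of $K$, there is a constant $C_1$ such that
\[
\Big|\int_QK(x,y)\,dw(x)\Big|\gtrsim\frac{w(Q)}{\dist(y,Q)^d}\qquad\text{if }\dist(y,Q)\ge C_1\ell(Q).
\]
Applying $T'$ to $\chi_Qw$, we obtain
\begin{equation}\label{tail}
w(Q)\int_{\dist(y,Q)\ge C_1\ell(Q)}\frac{d\si(y)}{\dist(y,Q)^{2d}}\lesssim\fN^2 .
\end{equation}

Since there is no common point mass, the diagonal has $w\times\si$ measure zero. Partition the rest of $Q\times Q$ into the maximal products $Q_1\times Q_2$ of dyadic subcubes of $Q$ of equal size with $\dist(Q_1,Q_2)\ge C_1\ell(Q_1)$. By maximality, $\dist(Q_1,Q_2)\lesssim\ell(Q_1)$, so each cube occurs in boundedly many pairs. By \eqref{tail}, and by Cauchy--Schwarz in each generation,
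\[
w(Q)\si(Q)\lesssim\fN\sum\ell(Q_1)^d\big(w(Q_1)\si(Q_2)\big)^{1/2}\lesssim\fN\,\ell(Q)^d\big(w(Q)\si(Q)\big)^{1/2}.
\]
Thus $[\si,w]_{A_2}\lesssim\fN^2$. This bounds the part of $P(Q,\si)w_Q$ that comes from $\dist(y,Q)<C_1\ell(Q)$. Since $d\le\delta$, the other part is bounded by \eqref{tail}. The same argument applies with the two measures interchanged.\qed

\section{Conjectures}

Let $\delta<d=n$. The proof of Lemma \ref{example}, with $\psi=\psi_{2m+1}$, shows that the best constant in \eqref{maineq} grows at least like $\sqrt k$. Our upper bound is exponential in $k$, because each step of the induction in Lemma \ref{short} loses a constant factor. We expect that these losses can be made additive.

\begin{conjecture}
Theorem \ref{main} holds with $C(k+1)$ in place of $C^{k+1}$. Consequently
\[
\fN\lesssim\Big(1+\log^*\frac{[\si,w]_{\mathcal A_2}}{[\si,w]_{A_2}}\Big)\big([\si,w]_{A_2}^{1/2}+\fT+\fT'\big).
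\]
\end{conjecture}

We have not treated $p\ne2$, nor kernels with only a Dini modulus of continuity.

\begin{thebibliography}{LSSUW}

\bibitem[ASU]{ASU} M. Alexis, E. T. Sawyer and I. Uriarte-Tuero, \emph{A weak to strong type $T1$ theorem for general smooth Calder\'on-Zygmund operators with doubling weights, II}, arXiv:2111.06277.

\bibitem[CRV]{CRV} D. Cruz-Uribe, A. Reznikov and A. Volberg, \emph{Logarithmic bump conditions and the two-weight boundedness of Calder\'on-Zygmund operators}, Adv. Math. 255 (2014).

\bibitem[H]{H} T. Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, Proc. Lond. Math. Soc. 117 (2018).

\bibitem[HP]{HP} T. Hyt\"onen and C. P\'erez, \emph{The $L(\log L)^\epsilon$ endpoint estimate for maximal singular integral operators}, J. Math. Anal. Appl. 428 (2015).

\bibitem[L]{L} M. T. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. 163 (2014).

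\bibitem[LSSU]{LSSU} M. T. Lacey, E. T. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. 163 (2014).

\bibitem[LSSUW]{LSSUW} M. T. Lacey, E. T. Sawyer, C.-Y. Shen, I. Uriarte-Tuero and B. D. Wick, \emph{Two weight inequalities for the Cauchy transform from $\R$ to $\mathbb C_+$}, arXiv:1310.4820.

\bibitem[LSU1]{LSU1} M. T. Lacey, E. T. Sawyer and I. Uriarte-Tuero, \emph{Two weight inequalities for discrete positive operators}, arXiv:0911.3437.

\bibitem[LSU2]{LSU2} M. T. Lacey, E. T. Sawyer and I. Uriarte-Tuero, \emph{A characterization of two weight norm inequalities for maximal singular integrals with one doubling measure}, Anal. PDE 5 (2012).

\bibitem[LSU3]{LSU3} M. T. Lacey, E. T. Sawyer and I. Uriarte-Tuero, \emph{A two weight inequality for the Hilbert transform assuming an energy hypothesis}, J. Funct. Anal. 263 (2012).

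\bibitem[LW]{LW} M. T. Lacey and B. D. Wick, \emph{Two weight inequalities for Riesz transforms: uniformly full dimension weights}, arXiv:1312.6163.

\bibitem[LSSW]{LSSW} J. Li, C.-Y. Shen, E. T. Sawyer and B. D. Wick, \emph{Two-weight $T1$ theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve}, arXiv:2610.16123.

\bibitem[NTV1]{NTV1} F. Nazarov, S. Treil and A. Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on-Zygmund operators on nonhomogeneous spaces}, Int. Math. Res. Not. (1998).

\bibitem[NTV2]{NTV2} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem[NTV3]{NTV3} F. Nazarov, S. Treil and A. Volberg, \emph{Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures}, arXiv:1003.1596.

\bibitem[S]{S} E. T. Sawyer, \emph{A characterization of a two-weight norm inequality for maximal operators}, Studia Math. 75 (1982).

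\bibitem[SSU1]{SSU1} E. T. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{A two weight theorem for $\alpha$-fractional singular integrals with an energy side condition}, Rev. Mat. Iberoam. 32 (2016).

\bibitem[SSU2]{SSU2} E. T. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Energy counterexamples in two weight Calder\'on-Zygmund theory}, Int. Math. Res. Not. (2021).

\bibitem[TV]{TV} S. Treil and A. Volberg, \emph{Entropy conditions in two weight inequalities for singular integral operators}, Adv. Math. 301 (2016).

\bibitem[V]{V} A. Volberg, \emph{Calder\'on-Zygmund capacities and operators on nonhomogeneous spaces}, CBMS Regional Conference Series in Mathematics 100, Amer. Math. Soc., 2003.

\bibitem[Z]{Z} Y. Zhou, \emph{The separated Orlicz bump theorem in $L^2$}, arXiv:2610.35949.

\end{thebibliography}

\end{document}
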